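\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\lt}{\langle t\rangle}

\title[Spectral curves in the Weyl algebra]{Most curves are not spectral curves of bounded rank in the Weyl algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

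\begin{document}

\begin{abstract}
We prove that, for each fixed rank, most smooth curves of large genus are not spectral curves of commuting ordinary differential operators with polynomial coefficients, however large the degrees of the coefficients may be. The obstruction is an inequality between the first eigenvalue and the injectivity radius of the hyperbolic metric on the curve. It applies to very general curves, to random curves and to congruence Shimura curves.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

Burchnall and Chaundy \cite{BC} found that two commuting ordinary differential operators satisfy a polynomial relation. De Jeu, Svensson and Silvestrov \cite{JSS} showed that the determinant which produces this relation also works in the $q$-deformed Heisenberg algebra. Results of this kind attach an algebraic curve, the spectral curve, to a commutative subalgebra. They lead to the converse question: which curves are obtained? We study it for $q=1$, that is, for the Weyl algebra $\CC[x][\partial]$.

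For operators with analytic coefficients there is no restriction. By Krichever's classification \cite{Kr}, the ring of functions on any smooth projective curve with one point removed is a ring of commuting operators, and its rank, which is the greatest common divisor of their orders, can be prescribed. For polynomial coefficients most of what is known consists of constructions. Dixmier \cite{Di} found the first elliptic spectral curves. All elliptic curves occur in rank two \cite{MZ}, and so does the generic curve of genus two \cite{DM}. Mironov \cite{Mi} constructed examples of rank two and of every genus, and Mokhov \cite{Mo} examples of every genus and every rank greater than one. On the negative side, Makar-Limanov \cite{ML} proved that in rank one the spectral curve is rational. To our knowledge, for no rank $r\geq2$ was any curve known not to occur. Counting parameters does not settle the matter, because the curve and the rank do not bound the degrees of the coefficients \cite{MZ}.

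In this paper we give an obstruction which is valid in every rank and does not involve the degrees. Theorem~\ref{mainthm} says that a smooth spectral curve of bounded rank, with its hyperbolic metric, cannot have both a spectral gap and a large injectivity radius. Most curves of large genus have both. In particular, for every $r$, the very general curve of sufficiently large genus is not a spectral curve of rank $r$ in the Weyl algebra. The same holds for trigonometric polynomial coefficients, and for rational coefficients with a bounded number of poles of arbitrary orders.

Two questions are not answered here. The genus from which the obstruction takes effect grows with the rank, so we do not obtain one curve which is excluded in all ranks at once. We also assume that the spectral curve itself is smooth, and we claim nothing about normalizations of singular spectral curves.

\section{Basic notions and statement of the result}\label{sec:basic}

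This section contains the definitions, the main theorem with its consequences, and an outline of the proof.

For a non-empty finite set $S\subset\PP^1$, let $\cD(\PP^1\setminus S)$ be the algebra of differential operators generated by the functions and vector fields which are regular outside $S$. For $S=\{\infty\}$ this is the Weyl algebra. For $S=\{0,\infty\}$ it becomes, after an exponential change of variable, the algebra of operators with trigonometric polynomial coefficients.

Throughout, $C$ is a smooth projective connected complex curve of genus $g\geq2$.

\begin{defn}
The curve $C$ is \emph{spectral of type $(r,k)$} if there are a point $p\in C$, a set $S\subset\PP^1$ with $k\geq1$ elements, and an embedding of $\CC$-algebras
\[
R=\cO(C\setminus\{p\})\hookrightarrow\cD(\PP^1\setminus S)
\]
of rank $r$, which means that $r$ is the greatest common divisor of the orders of the operators in the image.
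\end{defn}

Give $C$ its conformal metric of curvature $-1$. Let $\lambda_1(C)$ be the least positive eigenvalue of the Laplacian, $\sys(C)$ the length of a shortest closed geodesic, and $\inj(y)$ the injectivity radius at $y\in C$. Put
\[
\beta(C)=\frac1{4\pi(g-1)}\int_C\frac{d\mathrm{A}(y)}{\log\cosh(\inj(y)/2)}.
\]
This mean value is small when the injectivity radius is large. An embedded disc has area at most $4\pi(g-1)$, and $\inj\geq\sys/2$, so that
\begin{equation}\label{eq:beta}
\frac2{\log g}\leq\beta(C)\leq\frac1{\log\cosh(\sys(C)/4)}.
\end{equation}

\begin{thm}\label{mainthm}
There is an absolute constant $A$ such that every curve $C$ of genus at least two which is spectral of type $(r,k)$ satisfies
\[
\lambda_1(C)^2\leq(2rk)^A\,\beta(C).
\]
In particular, $\lambda_1(C)^2\log\cosh(\sys(C)/4)\leq(2rk)^A$.
\end{thm}

\begin{cor}\label{cor}
Fix $B\geq1$. Let $Z_g$ be the set of curves in the moduli space $\mathcal M_g$ which are spectral of some type $(r,k)$ with $r,k\leq B$.
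\begin{enumerate}
\item The set $Z_g$ misses a subset of $\mathcal M_g$ which is open in the classical topology and whose Weil--Petersson probability tends to $1$ as $g\to\infty$.
\item For all sufficiently large $g$, the set $Z_g$ lies in a countable union of proper subvarieties of $\mathcal M_g$, and it misses some curves defined over number fields.
\item Let $C$ run through the Shimura curves of principal congruence prime level attached to a fixed indefinite quaternion division algebra over $\mathbb Q$, as in \cite{BS}. If $C$ is spectral of type $(r,k)$, then $rk\geq\varepsilon(\log g)^{1/A}$, where $\varepsilon>0$ does not depend on the level.
\end{enumerate}
\end{cor}

\begin{ex}
Mironov's operator $(\partial^2+x^3+\alpha_1x+\alpha_0)^2+g(g+1)x$ commutes with an operator of order $4g+2$, and their spectral curve is hyperelliptic of genus $g$ \cite{Mi}. A hyperelliptic curve has $\lambda_1\leq4/(g-1)$ by \cite{YY}, in agreement with the theorem.
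\end{ex}

From now on we fix an embedding of type $(r,k)$ and identify $R$ with its image. A \emph{constant}, written $c,c_1,c_2,\dots$, is a positive number which depends only on $r$ and $k$ and is bounded by an absolute power of $2rk$. We write $X\lesssim Y$ if $X\leq cY$ for a constant $c$. For a vector bundle on $C$, the largest and smallest Harder--Narasimhan slopes are denoted by $\mu_{\max}$ and $\mu_{\min}$.

The proof compares two estimates for one integer. The common eigenfunctions of $R$ give rise to a vector bundle $F$ of rank $r$ on $\PP^1\times C$, with a connection along $\PP^1$. Put $n=-\chi(F)$, and let $s$ be the number, defined in \eqref{eq:s}, which measures the degrees of the coefficients. We will show that
\[
\lambda_1(C)^2g^2s\lesssim n\lesssim\beta(C)g^2s
\]
unless $\lambda_1(C)g\lesssim1$. We have no control over $s$, but it cancels.

The upper bound holds because $F$ has cohomology on $\{x\}\times C$ only if $x$ is a singular point of the operators. A large injectivity radius keeps this cohomology small. For the lower bound we expand eigenfunctions at a point of $S$. The $j$-th coefficient, as a function on $C$, has a pole of order only about $j/s$ at $p$. If $n$ were small, these coefficients would give a vector bundle on $C$ with small slope and many sections, and a spectral gap forbids this. That bundle may have arbitrarily large rank, so the last estimate has to be uniform in the rank.

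Section~\ref{sec:newton} deals with the Newton polygons of the elements of $R$. In Section~\ref{sec:bundle} we construct $F$ and bound $n$ in terms of the cohomology of the singular fibres. Section~\ref{sec:formal} is devoted to the formal eigenfunctions. Section~\ref{sec:hyperbolic} contains the two estimates which use the hyperbolic metric. The lower bound for $n$ is obtained in Section~\ref{sec:zero}, and the theorem and its corollary are proved in Section~\ref{sec:proof}.

\section{Newton polygons}\label{sec:newton}

Let $K$ be the function field of $C$, let $z\in K$ be a local parameter at $p$, and put $\delta(f)=-\ord_pf$. All sufficiently large integers are values of $\delta$ on $R$. By L\"uroth's theorem $R$ does not embed in a field of rational functions in one variable, so some element of $R$ has positive order.

A real valuation of $K$ over $\CC$ which is negative on some element of $R$ is a positive multiple of $\ord_p$. Therefore $f\in R$ has order $r\delta(f)$. Two elements of $R$ with the same leading term at $p$ then have the same principal symbol. Since symbols are multiplicative, there is a rational section $a$ of $T_{\PP^1}^{\otimes r}$ such that $f=z^{-d}+\cdots$ has symbol $a^d$. It is regular outside $S$. Let $\Sigma$ be the union of $S$ and the set of zeros of $a$. We fix a non-constant $P\in R$, of order $N=r\delta(P)\geq2$.

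Let $x_0\in\PP^1$, choose a M\"obius coordinate $t$ vanishing at $x_0$, and put $\theta=t\,d/dt$. Let $\eta$ be a Puiseux series in $t$ and let $\gamma\geq0$. For an operator $Q=\sum_jq_j(t)(\theta-\eta)^j$ with Puiseux coefficients put
\[
\deg_{\eta,\gamma}Q=\max_j(\gamma j-\ord_tq_j).
\]
This degree is additive on products, and it equals $\deg_{0,\gamma}$ if $\gamma\geq-\ord_t\eta$. The terms which attain the maximum make up the leading form of $Q$. As a function of $\gamma$ the degree is convex and piecewise linear. Its right and left slopes are the largest and the smallest $j$ occurring in the leading form.

The following lemma is a variant of an argument in \cite{ML}.

\begin{lem}\label{lem:positive}
For all $x_0$, $\eta$ and $\gamma\geq0$ there is a number $w_\eta(\gamma)>0$ such that $\deg_{\eta,\gamma}f=w_\eta(\gamma)\delta(f)$ for all non-zero $f\in R$.
\end{lem}

\begin{proof}
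Since $-\deg_{\eta,\gamma}$ defines a valuation of $K$, it suffices to show that $\deg_{\eta,\gamma}P>0$. If this fails, let $\gamma_1$ be the largest zero of $\gamma\mapsto\deg_{\eta,\gamma}P$. It is rational, and the leading form of $P$ for $\gamma_1$ is a non-constant polynomial in $y=t^{\gamma_1}(\theta-\eta)$. Hence all non-zero elements of $\CC[P]$ have degree zero. As $K$ is algebraic over $\CC(P)$, so do all non-zero elements of $R$. Taking leading forms now embeds $R$ in $\CC[y]$, which is impossible.
\end{proof}

Because $\delta$ takes two consecutive values on $R$, the slopes of $w_\eta$ are integers between $0$ and $r$, and $w_\eta(0)\in\frac1e\ZZ$ if $\eta\in\CC((t^{1/e}))$. Let $\gamma(x_0)\geq0$ be the least number beyond which $w_0$ has slope $r$. Then
\[
w_0(\gamma)=r\gamma-o(x_0)\quad\text{for }\gamma\geq\gamma(x_0),\qquad\text{where }o(x_0)=\ord_{x_0}a-r.
\]

A $1$-form $\omega$ which is regular outside $S$ defines an automorphism of $\cD(\PP^1\setminus S)$, which fixes the functions and sends a vector field $v$ to $v+\omega(v)$. It preserves orders and symbols.

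\begin{lem}\label{lem:normalize}
After applying such an automorphism, the following hold.
\begin{enumerate}
\item If $x_0\notin S$, then $\gamma(x_0)\leq\ord_{x_0}a$.
\item If $x_0\in S$, then $w_\eta(0)\geq\gamma(x_0)-o(x_0)$ for all $\eta$.
\end{enumerate}
\end{lem}

\begin{proof}
The slopes of $w_0$ to the left of $\gamma(x_0)$ are at most $r-1$, so $w_0(0)\geq\gamma(x_0)-o(x_0)$. If $x_0\notin S$, then $P$ has regular coefficients with respect to $d/dt$, so $w_0(0)\leq r$. This gives (1).

The numbers $\gamma(x_0)$ are rational, with denominators at most $N$. We can therefore choose the automorphism so that $\sum_{x_0\in S}\gamma(x_0)$ is minimal. Let $x_0\in S$ and $\gamma_1=\max(\gamma(x_0),-\ord_t\eta)$. Then $w_\eta(\gamma_1)=r\gamma_1-o(x_0)$. Thus (2) holds unless $\gamma_1>0$ and the left slope of $w_\eta$ at $\gamma_1$ is $r$.

In that case the leading form of $P$ for $\deg_{0,\gamma_1}$ is a monomial in $t$ times $(\theta-\alpha t^{-\gamma_1})^N$, where $\alpha$ is the coefficient of $t^{-\gamma_1}$ in $\eta$. If $\alpha=0$, then $\gamma_1=\gamma(x_0)$ and $w_0$ has slope $r$ to the left of $\gamma(x_0)$, contrary to the definition. If $\alpha\neq0$, then $w_0$ has a break at $\gamma_1$, so again $\gamma_1=\gamma(x_0)$. Moreover $\gamma_1$ is an integer, since only integral powers of $t$ occur in $P$. The form $\alpha t^{-\gamma_1-1}dt$ has no pole except $x_0$. Its automorphism lowers $\gamma(x_0)$ and changes $\gamma$ at no other point, which contradicts minimality.
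\end{proof}

We assume this normalization from now on, and put
\begin{equation}\label{eq:s}
\sigma(x_0)=\lceil\gamma(x_0)\rceil,\qquad s=1+\sum_{x_0\notin S}\ord_{x_0}a+\sum_{x_0\in S}\sigma(x_0).
\end{equation}
The divisor of $a$ has degree $2r$. Together with part (1) this gives
\begin{equation}\label{eq:sums}
|\Sigma|\lesssim s,\qquad\sum_{x_0\in\Sigma}\sigma(x_0)\leq s,\qquad\sum_{x_0\in\Sigma}\bigl(r\sigma(x_0)-o(x_0)\bigr)\lesssim s.
\end{equation}
It also gives $\sum_{x_0\in S}(\gamma(x_0)-o(x_0))\geq s-1-k-r$. Choose a point of $S$ where the summand is largest, and choose the coordinate $x$ so that this point is $\infty$, with $t=1/x$. Put
\[
w=\max\bigl(1/r,\ (s-1-k-r)/k\bigr).
\]
Then $s\lesssim w$. By the two lemmas, at the point $\infty$ we have
\begin{equation}\label{eq:w}
w_\eta(0)\geq w\qquad\text{whenever }\eta\in\CC((t^{1/e}))\text{ with }e\leq r.
\end{equation}

\section{The spectral bundle}\label{sec:bundle}

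We first recall the standard construction \cite{Kr,Mu} over $X=\PP^1\setminus\Sigma$. Regard $\cD=\cO(X)[\partial]$ as a module over $\cO(X)\otimes R$, with $\cO(X)$ acting on the left and $R$ on the right. Left multiplication by vector fields is an $R$-linear connection $\nabla$. The module $\cD$ is free of rank $N$ over $\cO(X)[P]$. Its fibres over the points of $X$ are therefore torsion-free $R$-modules of rank $r$. Since $C$ is smooth, $\cD$ is a vector bundle of rank $r$ on $X\times(C\setminus\{p\})$.

Its completion along $p$ is the module $\cO(X)((\partial^{-1}))$ of pseudodifferential operators. Those of order less than $j$ form a free $\cO(X)[[z]]$-module with basis $\partial^{j-r},\dots,\partial^{j-1}$. They define an extension $F_j$ of $\cD$ to $X\times C$, and
\[
F_j\subset F_{j+1},\qquad F_{j+r}=F_j(p),\qquad\nabla F_j\subset F_{j+1}.
\]
Put $F=F_0$. A pseudodifferential operator is uniquely the sum of a differential operator and an operator of negative order. Hence the restriction $F|_{x_0}$ of $F$ to $\{x_0\}\times C$ satisfies
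\begin{equation}\label{eq:acyclic}
H^0(C,F|_{x_0})=H^1(C,F|_{x_0})=0\qquad(x_0\in X).
\end{equation}
In particular it has slope $g-1$. Let $M$ be the generic fibre of $F$. It is a connection of rank $r$ over $K(x)$.

\begin{lem}\label{lem:irreducible}
Let $L_0$ be a field extension of $\CC$ and let $L$ be the fraction field of $L_0\otimes_\CC K$. Then the connection $M\otimes_{K(x)}L(x)$ is irreducible.
\end{lem}

\begin{proof}
A non-zero subconnection meets $L_0(x)[\partial]$ in a non-zero left ideal $I$ which is stable under $R$. The quotient $L_0(x)[\partial]/I$ is finite dimensional over $L_0(x)$ and torsion-free over $L_0(x)\otimes R$. Hence it is zero.
\end{proof}

To extend the bundles over $\Sigma$ we use Langton's elementary modifications \cite{La}.

\begin{pro}\label{pro:extension}
The $F_j$ extend to vector bundles on $\PP^1\times C$, with $F_{j+r}=F_j(p)$ and with $F_{j+1}/F_j$ a line bundle on $\PP^1\times\{p\}$, in such a way that:
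\begin{enumerate}
\item for $x_0\in\Sigma$, the operator $\Theta=t^{\sigma(x_0)}\nabla_\theta$ maps $F_j$ to $F_{j+1}$ near $\{x_0\}\times C$;
\item for $x_0\in\Sigma$, the Harder--Narasimhan slopes of $F|_{x_0}$ lie between $g-1-r$ and $g-1+r$;
\item the restriction of $F$ to the generic line $\PP^1_K$ is $\bigoplus_i\cO(d_i)$ with $0\leq d_i\lesssim s$.
\end{enumerate}
\end{pro}

\begin{proof}
Let $x_0\in\Sigma$ and write $P=\sum_{j\leq N}p_j(t)(t^{\sigma(x_0)}\theta)^j$. Since $\sigma(x_0)\geq\gamma(x_0)$, the coefficient $p_N$ has the least order in $t$. This order is negative by Lemma~\ref{lem:positive}. In $M$, the operator $P$ multiplies the vector $1$ by the scalar $P\in K$. It follows that the vectors $\Theta^j1$, $j<N$, span a $\Theta$-stable lattice in $M$ over the local ring of the curve $\{x_0\}\times C$.

Choose a $\Theta$-stable lattice for each $x_0\in\Sigma$. Extend $F_j$ as the sheaf of those elements of $M$ which lie in the prescribed lattice along every curve. It is reflexive on a smooth surface, hence locally free. The quotient $F_{j+1}/F_j$ is torsion-free of rank one on $\PP^1\times\{p\}$, and (1) holds. By \eqref{eq:acyclic}, the direct image of $F$ on $\PP^1$ is zero, and the first higher direct image has finite length. This length is
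\[
n=-\chi(F)\geq0.
\]
We choose the lattices so that $n$ is minimal.

The operator $\Theta$ induces an $\cO_C$-linear map $V\to V(p)$, where $V=F|_{x_0}$. Suppose that two consecutive Harder--Narasimhan slopes of $V$ differ by more than $1$. The corresponding subbundle $V'$ is then mapped to $V'(p)$, and $\chi(V')>0$. The kernel of $F\to V/V'$ comes from another $\Theta$-stable lattice, and for it $n$ is replaced by $n-\chi(V')$. This is impossible, and (2) follows.

By (1) and \eqref{eq:sums}, the polar divisor of $\nabla$ on $\PP^1_K$ has degree $\lesssim s$. A larger gap between consecutive $d_i$ would give a subconnection, which Lemma~\ref{lem:irreducible} excludes. So (3) holds after twisting by a multiple of $\{\infty\}\times C$. This twist affects neither (1), nor (2), nor $n$.
\end{proof}

\begin{pro}\label{pro:upper}
We have $n\lesssim sg\max_{x_0\in\Sigma}h^0(C,F|_{x_0})$.
\end{pro}

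\begin{proof}
Fix $x_0\in\Sigma$ and put $\kappa=r\sigma(x_0)-o(x_0)$. Over $\CC[[t]]$, the cohomology of $F$ along $C$ is computed, compatibly with base change, by a diagonal matrix of size $h^0(F|_{x_0})$ whose entries are positive powers of $t$. The contribution of $x_0$ to $n$ is the sum of the exponents. By \eqref{eq:sums} it is enough to show that each exponent $\alpha$ satisfies
\begin{equation}\label{eq:exponent}
\alpha\leq2(g+r)(\kappa+r).
\end{equation}

By base change and Serre duality there are global sections $\psi$ of $F/t^\alpha$ and $\psi^*$ of $(F^\vee\otimes\omega_C)/t^\alpha$ which are non-zero modulo $t$. By Proposition~\ref{pro:extension}(2), their reductions modulo $t$ vanish at $p$ to order less than $g+r$. The residue theorem on $C$ gives
\begin{equation}\label{eq:residue}
\Res_p\langle\psi^*,\Theta^i\psi\rangle\equiv0\pmod{t^\alpha}\qquad(i\geq0).
\end{equation}
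Lift the germs of $\psi$ and $\psi^*$ at $(x_0,p)$ to $\CC[[t,z]]$. We will find an $i$ for which the order of this residue can be computed.

Choose local sections $e_j$ of $F_j$ which generate $F_j/F_{j-1}$, with $e_{j+r}=z^{-1}e_j$. Then $\Theta e_j\equiv b_j(t)e_{j+1}$ modulo $F_j$. Put $\kappa_j=\ord_tb_j\geq0$. On the successive quotients, $\Theta^r$ is multiplication by $z^{-1}$ times the ratio of the symbol of $(t^{\sigma(x_0)}\theta)^r$ to $a$. Hence any $r$ consecutive $\kappa_j$ have sum $\kappa$.

Fix an irrational $\vartheta\in(0,1)$, and define $v_j$ for $j\in\ZZ$ by $v_0=0$ and $v_{j+1}=v_j-\kappa_j-\vartheta$. For a non-zero $\varphi=\sum_{j\leq J}f_j(t)e_j$ put
\[
v(\varphi)=\min_j(\ord_tf_j+v_j).
\]
The minimum is attained at exactly one index, which we call the leading index of $\varphi$. In $\Theta(t^le_j)$ the term $t^lb_je_{j+1}$ has value $l+v_j-\vartheta$, and all other terms have value at least $l+v_j$. So $\Theta$ lowers $v$ by $\vartheta$ and raises the leading index by one.

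Put $g_j=\Res_p\langle\psi^*,e_j\rangle\in\CC[[t]]$, which is zero for $j\leq0$. The minimum $v^*$ of $\ord_tg_j-v_j$ is attained at exactly one index $j_1>0$. The leading index $j_0$ of $\psi$ is at most $0$. For $i=j_1-j_0$ the leading index of $\Theta^i\psi$ is $j_1$, and therefore
\[
\ord_t\Res_p\langle\psi^*,\Theta^i\psi\rangle=v(\psi)-i\vartheta+v^*.
\]
By \eqref{eq:residue}, $\alpha\leq v(\psi)+v^*$. The bound on the orders of vanishing shows that $\psi$ has a unit coefficient, and that some $g_j$ is a unit, at indices with $|j|\leq r(g+r)$. For such indices $|v_j|\leq(g+r)(\kappa+r)$. This proves \eqref{eq:exponent}.
\end{proof}

\section{Formal eigenfunctions}\label{sec:formal}

In this section we work at $\infty$, with $t=1/x$, and we write $\ell$ for $\log t$. The aim is a bundle of formal eigenfunctions which is not too negative and whose coefficients have slowly growing poles at $p$. Fix an irrational number $u$ with $w/2<u<w$. Then $s\lesssim u$.

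\begin{pro}\label{pro:T}
There are a constant $c_1$, an integer $e\geq1$, an element $b\in\CC[t^{-1/e}]$ with $\ord_tb\geq-\sigma(\infty)$, and a non-zero vector bundle $T$ on $C$ with
\[
\rk T\leq r,\qquad\mu_{\min}(T)\geq1-g-c_1,
\]
for which the following holds. For open $U\subset C$, a section $y$ of $T$ over $U$ and a section $v$ of $F$ over the formal neighbourhood of $\{\infty\}\times U$ have a pairing
\[
y(v)=\sum_{j\in\frac1e\ZZ,\ j\geq0}f_jt^j\in K[[t^{1/e}]][\ell].
\]
It is $\cO_C$-linear in $y$ and $\cO_C[[t]]$-linear in $v$, and:
\begin{enumerate}
\item $y(\nabla_\theta v)=(\theta+b)y(v)$;
\item $f_j$ is regular on $U\setminus\{p\}$, and has a pole of order at most $j/u$ at $p$ if $p\in U$;
\item if $y\neq0$, then $f_0\neq0$ for some local section $v$.
\end{enumerate}
\end{pro}

The proof has three steps. We construct all formal eigenfunctions, choose a good basis for them at $p$, and select $T$ by comparing degrees.

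We use the Hukuhara--Turrittin theorem in the following form \cite[Chapter 3]{PS}. For an operator $Q=Q(t,\theta)$ put $Q_b=Q(t,\theta+b)$. There are an integer $e$ and finitely many $b\in\CC[t^{-1/e}]$, pairwise incongruent modulo $\frac1e\ZZ$, such that the kernels of the $P_b$ on $\CC((t^{1/e}))[\ell]$ are non-zero and have total dimension $N$. The contribution to this dimension of all $b$ with a given polar part $\eta$ is the right slope of $\gamma\mapsto\deg_{\eta,\gamma}P$ at $0$. The pole order of each $b$ is at most the largest slope $\gamma(\infty)$ of the Newton polygon of $P$.

By Lemma~\ref{lem:positive} each such contribution is a multiple of $\delta(P)$. So there are at most $r$ polar parts. They are permuted by the Galois group over $\CC((t))$, hence each has ramification index at most $r$. By \eqref{eq:w} we have $w_b(0)\geq w$ for all these $b$.

Write $\xi$ for $P$ when it is used as a scalar. For $\Lambda$ equal to $\CC[\xi]$, $R$ or $\CC((z))$, let $\Lambda\lt$ be the ring of those series $\sum f_jt^j\in\Lambda((t^{1/e}))$ for which $\ord_pf_j+j/w$ is bounded below. Let $\cD^\vee$ be the dual bundle of $\cD$, with the dual connection $\nabla^\vee$.

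\begin{lem}\label{lem:solutions}
There are finitely generated projective $R$-modules $\cS_b$ and an isomorphism
\[
\bigoplus_b\cS_b\otimes_RR\lt[\ell]\ \xrightarrow{\ \sim\ }\ \cD^\vee\otimes_{\cO(X)\otimes R}R\lt[\ell]
\]
under which $\cS_b$ is annihilated by $\nabla^\vee_\theta+b$.
\end{lem}

\begin{proof}
We have $P_b=t^{-m}\bigl(I(\theta)+\text{terms of positive order in }t\bigr)$, where $m\geq w\delta(P)$ and $I$ is a non-zero polynomial. The operator $I(\theta)$ is surjective on every $t^j\CC[\ell]$. For all but finitely many $j$ it is bijective and preserves the degree in $\ell$. Solving term by term, we obtain a right inverse $J$ of $P_b$ on $\CC((t^{1/e}))[\ell]$. It raises the order in $t$ by at least $m$, and on series of high order it does not raise the degree in $\ell$. If $P_by=0$, then
\[
y(\xi)=\sum_{i\geq0}\xi^iJ^iy
\]
lies in $\CC[\xi]\lt[\ell]$ and satisfies $P_by(\xi)=\xi y(\xi)$.

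Starting from bases of the kernels, we obtain $N$ solutions. They are independent for every complex value of $\xi$, because $y\mapsto y(\xi)$ preserves lowest order terms. Their Wronskian $\det\bigl((\theta+b)^jy(\xi)\bigr)$ satisfies a first order equation, which does not involve $\xi$ since $N\geq2$. It is thus a non-zero element of $\CC((t^{1/e}))$ times a polynomial in $\xi$ without zeros, and so it is a unit.

Consequently the $N$ maps $Q\mapsto Q_by(\xi)$ identify $\cD\otimes_{\cO(X)[\xi]}\CC[\xi]\lt[\ell]$ with a free module on whose coordinates $\nabla_\theta$ acts as $\theta+b$. The kernel $V_b$ of $\nabla_\theta-b$ is the $\CC[\xi]$-span of the basis vectors belonging to $b$. It is stable under $R$ and torsion-free, hence projective over $R$. The ring $R$ has a basis over $\CC[\xi]$ whose pole orders are distinct modulo $\delta(P)$, so $R\otimes_{\CC[\xi]}\CC[\xi]\lt=R\lt$. Therefore $\bigoplus_bV_b\otimes_RR\lt[\ell]$ maps isomorphically to $\cD\otimes_{\cO(X)\otimes R}R\lt[\ell]$. Now take duals.
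\end{proof}

Define a valuation on $\CC((z))\lt[\ell]$ by
\[
\nu\Bigl(\sum f_{j,i}t^j\ell^i\Bigr)=\min_{j,i}(\ord_pf_{j,i}+j/u),
\]
and extend it to the fraction field $\mathbb F$. The minimum exists because $u<w$. Since $u$ is irrational, each non-zero element of $\mathbb F$ has a leading term $\varphi(\ell)z^it^j$, with $\varphi$ a rational function. A frame of $F^\vee$ at $(\infty,p)$ turns the elements of $\cS_b\otimes_R\CC((z))$ into vectors in $\mathbb F^r$. The value of $\nu$ on a vector is the least value on its coordinates.

The next lemma is of the same kind as the effective bounds of Dwork and Robba \cite{DR}.

\begin{lem}\label{lem:basis}
There are bases of the spaces $\cS_b\otimes_R\CC((z))$, forming together vectors $y_1,\dots,y_r$, such that $\nu(y_i)\geq0$ for all $i$ and $\nu(\det(y_1,\dots,y_r))\lesssim1$.
\end{lem}

\begin{proof}
Start with any bases, and let $y_i$ belong to $b_i$. Let $\nu_i$ be the quotient valuation on $\mathbb F^r$ modulo the span of $y_1,\dots,y_i$. It is attained on representatives, since every subspace has an orthogonal complement spanned by coordinate vectors. We have
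\[
\nu(\det(y_1,\dots,y_r))=\sum_m\nu_{m-1}(y_m).
\]
The matrix of $\nabla^\vee_\theta$ has entries in $t^{-\sigma(\infty)}z^{-1}\CC[[t,z]]$. So each operator $\nabla^\vee_\theta+b_m$ lowers $\nu$, and all the $\nu_i$, by at most $\epsilon=1+\sigma(\infty)/u\lesssim1$.

Looking at leading terms, one sees that
\begin{equation}\label{eq:expanding}
\nu\bigl((\theta+b_m-b_i)f\bigr)\leq\nu(f)\qquad(f\in\mathbb F),
\end{equation}
unless $b_m=b_i$ and the leading term of $f$ lies in $\CC((z))$. Indeed, if $b_m-b_i$ is not constant, then it has negative value and dominates $\theta$. If it is a constant $\alpha$, then the leading term $\varphi z^lt^j$ is sent to $(\varphi'+(j+\alpha)\varphi)z^lt^j$.

Suppose that $y_1,\dots,y_{m-1}$ have been chosen. We adjust $y_m$ successively for $i=m-1,\dots,1$. Modulo $y_1,\dots,y_{i-1}$, write $y_m=fy_i+y'$ with $\nu_{i-1}(y')=\nu_i(y_m)$. Applying $\nabla^\vee_\theta+b_m$ gives
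\[
\nu\bigl((\theta+b_m-b_i)f\bigr)+\nu_{i-1}(y_i)\geq\nu_i(y_m)-\epsilon.
\]
In the exceptional case of \eqref{eq:expanding}, subtract the leading term of $f$ times $y_i$ from $y_m$. This is an admissible change of basis, and it raises $\nu(f)$. In the exceptional case $\nu(f)$ is an integer. So after finitely many such steps either \eqref{eq:expanding} holds or $\nu(f)$ is as large as we please. In both cases we get $\nu_{i-1}(y_m)\geq\nu_i(y_m)-\epsilon$. The later adjustments do not affect this inequality.

In the end $\nu_{m-1}(y_m)\leq\nu(y_m)+r\epsilon$ for all $m$. It remains to multiply each $y_m$ by a power of $z$ so that $0\leq\nu(y_m)<1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:T}]
Extend each $\cS_b$ to a vector bundle on $C$ by using the basis of Lemma~\ref{lem:basis} as a formal frame at $p$. Put $\cS=\bigoplus_b\cS_b$. Local sections of $\cS$ at $p$ have $\nu\geq0$.

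Filter the generic fibre of $\cS_b$ by the order in $t$ with respect to the lattice $F^\vee$. This gives a filtration by subbundles, with quotients $Q_{b,j}$ for $j\in\frac1e\ZZ$. The coefficient of $t^j$ defines an injection of $Q_{b,j}$ into $(F^\vee|_\infty)(\lceil j/u\rceil p)\otimes\CC[\ell]$. By Proposition~\ref{pro:extension}(2),
\begin{equation}\label{eq:Qmax}
\mu_{\max}(Q_{b,j})\leq1-g+j/u+r+1.
\end{equation}

Let $j_0$ be the order in $t$ of the determinant of the isomorphism in Lemma~\ref{lem:solutions}. Using a basis adapted to the filtrations, we see that $j_0\geq\sum_{b,j}j\rk Q_{b,j}$. The determinant is invertible. Hence it does not involve $\ell$, and its coefficient of $t^{j_0}$ is an isomorphism from $\det\cS$ to $\det F^\vee|_\infty$ away from $p$.

At $p$ put $\Delta=\det(y_1,\dots,y_r)$, which is a unit of $\CC((z))\lt$. If $\Delta_0$ is its lowest coefficient, then the lowest term of $\Delta^{-1}$ is $\Delta_0^{-1}t^{-j_0}$. Thus $-\nu(\Delta)\leq-\ord_p\Delta_0-j_0/u$, and
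\[
\deg\cS=r(1-g)-\ord_p\Delta_0\geq\sum_{b,j}(1-g+j/u)\rk Q_{b,j}-\nu(\Delta).
\]
The left hand side is $\sum\deg Q_{b,j}$, and $\nu(\Delta)\lesssim1$. In view of \eqref{eq:Qmax}, every non-zero $Q_{b,j}$ has $\mu_{\min}(Q_{b,j})\geq1-g+j/u-c$ for a constant $c$.

Fix $b$, and let $j$ be maximal with $Q_{b,j}\neq0$. Then $Q_{b,j}$ is a subbundle of $\cS_b$, and all its non-zero sections have order exactly $j$. Put $T=Q_{b,j}(-\lceil j/u\rceil p)$, let a section $y$ of $T$ act on $F$ as $t^{-j}y$, and replace $b$ by $b+j$. Then (1) and (3) hold. So does (2), since $\nu(t^{-j}y)\geq0$ for local sections of $T$ at $p$.
\end{proof}

\section{Sections of vector bundles on a hyperbolic surface}\label{sec:hyperbolic}

This section is independent of the preceding ones. The first estimate below is a mean value argument in the manner of DeGeorge and Wallach \cite{DW}. The second is a relative of the Yang--Yau inequality \cite{YY} and of its extension to vector bundles in \cite{AGL}.

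\begin{pro}\label{pro:sections}
Let $E$ be a vector bundle on $C$.
\begin{enumerate}
\item If $\mu_{\max}(E)\leq g-1$, then $h^0(E)\leq\frac12(g-1)\beta(C)\rk E$.
\item If $\mu_{\max}(E)\leq\frac12\lambda_1(C)(g-1)$, then $h^0(E)\leq4\rk E$.
\end{enumerate}
\end{pro}

\begin{proof}
Filtering $E$, we may assume that it is stable, of rank $\rho$ and slope $\mu\geq0$. By the theorem of Narasimhan and Seshadri \cite{NS}, it has a hermitian metric whose curvature is a constant scalar multiple of the area form.

(1) Uniformize $C$ by the unit disc, with coordinate $\zeta$ centred over $y\in C$. On the disc $E$ is trivial, with $|f|_E^2=|f|^2(1-|\zeta|^2)^{\mu/(g-1)}$. The area element is $4(1-|\zeta|^2)^{-2}$ times Lebesgue measure, and the disc $|\zeta|<\tanh(\inj(y)/2)$ embeds in $C$. Since $|f|^2$ is subharmonic and $\mu\leq g-1$, every holomorphic section satisfies
\[
\int_C|f|_E^2\,d\mathrm A\geq|f(y)|_E^2\int_{|\zeta|<\tanh(\inj(y)/2)}\frac4{1-|\zeta|^2}=8\pi\log\cosh(\inj(y)/2)\,|f(y)|_E^2.
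\]
Evaluation at $y$ has rank at most $\rho$. So for an orthonormal basis $f_i$ of $H^0(E)$ we have $\sum_i|f_i(y)|_E^2\leq\rho/(8\pi\log\cosh(\inj(y)/2))$. Integration gives (1).

(2) Write $\mathbb E$ for the mean over $C$, and give $H^0(E)$, of dimension $h$, the norm $(\mathbb E|f|_E^2)^{1/2}$. Let $\mathrm{ev}_y:H^0(E)\to E_y$ be evaluation, and put $\Phi(y)=(\mathrm{ev}_y^*\mathrm{ev}_y)^{1/2}$. Then $\Phi(y)$ has rank at most $\rho$, and $\mathbb E\Phi^2$ is the identity. Let $\|\cdot\|$ be the Hilbert--Schmidt norm.

For a holomorphic section $f$ and the Chern connection $\nabla^E$, the Bochner--Kodaira identity gives $\mathbb E|\nabla^Ef|^2=\frac\mu{2(g-1)}\mathbb E|f|^2$. The inequality of Araki and Yamagami \cite{AY} states that $\bigl\||X|-|Y|\bigr\|\leq\sqrt2\,\|X-Y\|$, where $|X|=(X^*X)^{1/2}$. Apply it to nearby evaluation maps, identifying the fibres by parallel transport. We find that $\Phi$ is Lipschitz and that
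\[
\mathbb E\|d\Phi\|^2\leq\frac{h\mu}{g-1}\leq\tfrac12\lambda_1(C)h.
\]
Put $\Psi=\mathbb E\Phi$. The Poincar\'e inequality gives $h-\|\Psi\|^2=\mathbb E\|\Phi-\Psi\|^2\leq h/2$. On the other hand $\Psi$ has operator norm at most $1$, because $|\Psi f|^2\leq\mathbb E|\Phi f|^2=|f|^2$. Hence
\[
h/2\leq\|\Psi\|^2=\mathbb E\tr(\Psi\Phi)\leq\mathbb E\tr\Phi\leq\sqrt\rho\;\mathbb E\|\Phi\|\leq\sqrt{\rho h},
\]
and $h\leq4\rho$.
\end{proof}

\section{A zero estimate}\label{sec:zero}

We will apply Proposition~\ref{pro:sections}(2) to the coefficients of the formal eigenfunctions. For this we must know that eigenfunctions at different points of $C$ are independent, in a quantitative sense. The argument is that of Shidlovskii's lemma \cite{Sh}.

Let $L$ be the function field of $C^{4r+1}$. Fix a non-zero rational section $y$ of $T$. Pull back $M$, the restriction of $F$ to $\PP^1_K$, and $y$ along the $i$-th embedding $K\to L$. This gives a connection $M^{(i)}$ over $L(x)$, a vector bundle $F^{(i)}$ on $\PP^1_L$, and a functional $y^{(i)}$. Put
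\[
E=\bigoplus_{i=1}^{4r+1}F^{(i)},\qquad Y(v_1,\dots,v_{4r+1})=\sum_iy^{(i)}(v_i)\in L((t^{1/e}))[\ell].
\]

\begin{lem}\label{lem:zero}
There is an integer constant $c_2$ such that $\ord_tY(v)<c_2D$ for every integer $D\geq s$ and every non-zero $v\in H^0(\PP^1_L,E(D\infty))$.
\end{lem}

\begin{proof}
The $M^{(i)}$ are irreducible by Lemma~\ref{lem:irreducible}. They are also pairwise non-isomorphic. Indeed, consider the valuation of $L(x)$ given by the divisor where the $i$-th coordinate equals $p$. For $j\neq i$, the connection $M^{(j)}$ has a lattice which is stable under $\nabla_\partial$. In $M^{(i)}$, on the other hand, the vectors $\nabla_\partial^m1=\partial^m$ have poles of unbounded order.

It follows that the subconnection generated by $v$ is a sum of some of the $M^{(i)}$. Let $E'$ be the corresponding summand of $E$, and $\rho\lesssim1$ its rank.

Put $q(x)=\prod_{x_0\in\Sigma\setminus\{\infty\}}(x-x_0)^{\sigma(x_0)+1}$ and $s_1=\deg q+\sigma(\infty)\lesssim s$. The operator $q\nabla_\theta$ creates no poles on the affine line, and it raises the pole order at $\infty$ by at most $s_1$. The vectors $v_m=(q\nabla_\theta)^mv$, $0\leq m<\rho$, are therefore sections of $E'(D_1\infty)$, where $D_1=D+\rho s_1$. They are generically a basis.

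By Proposition~\ref{pro:extension}(3), their wedge product is a non-zero section of a line bundle of degree $D_2\lesssim D$. So it vanishes at $\infty$ to order at most $D_2$. By Cramer's rule, $t^{D_2}$ times any section of $E'$ near $\infty$ is an $L[[t]]$-linear combination of the $v_m$. By Proposition~\ref{pro:T}(3), some $Y(v_m)$ has order at most $D_2$. But $Y(v_m)=(q(\theta+b))^mY(v)$ has order at least $\ord_tY(v)-\rho s_1$. Hence $\ord_tY(v)\leq D_2+\rho s_1\lesssim D$.
\end{proof}

\begin{pro}\label{pro:lower}
There is a constant $c_3$ such that $\lambda_1(C)^2g^2s\lesssim n$ whenever $\lambda_1(C)(g-1)\geq c_3$.
\end{pro}

\begin{proof}
Put
\[
m=\lfloor\lambda_1(C)(g-1)/8\rfloor,\qquad D=\lfloor mu/(1+c_2)\rfloor.
\]
Since $s\lesssim u$, we can choose $c_3$ so that $D\geq s$ and $2m+c_1\leq\frac12\lambda_1(C)(g-1)$. We then have $\lambda_1(C)g\lesssim m$ and $ms\lesssim D$.

Let $W$ be the direct image of $F(D\infty)$ on $C$. By Proposition~\ref{pro:extension}(3) it is a vector bundle of rank at least $D$, and the first higher direct image is a torsion sheaf. Twisting by $\{\infty\}\times C$ does not change $\chi(F)$. Hence $\chi(W)\geq-n$. We claim that
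\begin{equation}\label{eq:claim}
\mu_{\max}(W)<g-1-m.
\end{equation}
This gives $n\geq-\chi(W)\geq m\rk W\geq mD$, and thus the proposition.

Suppose that \eqref{eq:claim} fails. Then $W$ has a non-zero semistable subbundle $W'$ of slope at least $g-1-m$. Pair the sections of $W'$ with those of $T$, and discard all terms $t^j$ with $j\geq c_2D$. The result has values in a finite dimensional complex vector space $H$ of truncated series. By Proposition~\ref{pro:T}(2), its coefficients have poles only at $p$, of order at most $(D+c_2D)/u\leq m$. We obtain a map
\[
W'\otimes T(-mp)\longrightarrow\cO_C\otimes H.
\]
Let $G$ be its image. In characteristic zero $\mu_{\min}$ is additive on tensor products, so $\mu_{\min}(G)\geq-2m-c_1$. By Proposition~\ref{pro:sections}(2),
\[
h^0(G^\vee)\leq4\rk G\leq4r\rk W'.
\]
Let $H_0\subset H$ be the annihilator of the kernel of $H^*\to H^0(G^\vee)$. Then $G\subset\cO_C\otimes H_0$ and $\dim H_0\leq4r\rk W'$.

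Now pull back the generic fibre of $W'$ along the $4r+1$ embeddings $K\to L$. The direct sum of the results is a subspace of $H^0(\PP^1_L,E(D\infty))$ of dimension $(4r+1)\rk W'$. The truncation of $Y$ maps it to $L\otimes H_0$, and does so injectively by Lemma~\ref{lem:zero}. This contradicts the bound on $\dim H_0$.
\end{proof}

\section{Proof of Theorem~\ref{mainthm}}\label{sec:proof}

Let $x_0\in\Sigma$. By Proposition~\ref{pro:extension}(2), the bundle $(F|_{x_0})(-rp)$ has $\mu_{\max}\leq g-1$. So Proposition~\ref{pro:sections}(1) and \eqref{eq:beta} give
\[
h^0(F|_{x_0})\leq\tfrac12r(g-1)\beta(C)+r^2\lesssim g\beta(C).
\]
Proposition~\ref{pro:upper} now shows that $n\lesssim\beta(C)g^2s$.

If $\lambda_1(C)(g-1)\geq c_3$, we combine this with Proposition~\ref{pro:lower} and cancel $g^2s$, to obtain $\lambda_1(C)^2\lesssim\beta(C)$. Otherwise $\lambda_1(C)^2\lesssim g^{-2}$, and the same conclusion follows from \eqref{eq:beta}. This proves the theorem.\qed

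\begin{proof}[Proof of Corollary~\ref{cor}]
(1) We use three facts about the Weil--Petersson probability measure as $g\to\infty$. The probability that $\lambda_1>0.002$ tends to $1$ \cite{Mir}. The probability that $\sys<\epsilon$ is $O(\epsilon^2)$ for small $\epsilon$, uniformly for large $g$ \cite{Mir}. For each fixed $\rho$, the proportion of the area where $\inj<\rho$ tends to $0$ in probability \cite{Monk}. The last two facts show that $\beta$ tends to $0$ in probability. Hence the open set
\[
U_g=\{C:\lambda_1(C)^2>(2B^2)^A\beta(C)\}
\]
has probability tending to $1$. By the theorem it misses $Z_g$.

(2) For large $g$ the set $U_g$ is not empty. It then contains curves defined over number fields. It also contains a point which lies on no proper subvariety of $\mathcal M_g$ defined over $\mathbb Q$. All points of the latter kind are conjugate under the automorphisms of the field $\CC$, and these automorphisms preserve $Z_g$. So none of these points is in $Z_g$.

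(3) These curves satisfy $\sys\geq\frac43\log g-O(1)$ by \cite{BS}. They satisfy $\lambda_1\geq3/16$ by Selberg's theorem \cite{Se} and the Jacquet--Langlands correspondence \cite{JL}. Now apply the second inequality of the theorem.
\end{proof}

\end{document}
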